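\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Steiner's inequality for curvature integrals without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Steiner's perimeter inequality, in any codimension, to the higher order curvature integrals of non-convex sets. The symmetral of a $j$-convex domain can always be enclosed in a Steiner symmetric $j$-convex domain whose total $j$-th mean curvature exceeds that of the original one by as little as we wish. More generally, the outer quermassintegrals of an arbitrary compact set do not increase under Steiner symmetrization. We then discuss the equality cases and prove a P\'olya--Szeg\H o inequality for Hessian integrals.
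\end{abstract}
\maketitle

\section{Introduction}

Steiner symmetrization keeps the volume of a set and does not increase its perimeter. For a convex body more is true: none of the quermassintegrals, that is, of the integrals of the elementary symmetric functions of the principal curvatures, can increase (see \cite{Sc}).

For the perimeter, and for first order integrals of functions, convexity has long been known to be irrelevant, and the theory has reached a very fine form. The equality cases were studied by Chleb\'ik, Cianchi and Fusco \cite{CCF} and by Cianchi and Fusco \cite{CF} in codimension one. Higher codimensions were treated by Barchiesi, Cagnetti and Fusco \cite{BCF} for sets, and by Capriani \cite{Ca} for Sobolev and $BV$ functions and for convex functionals of the normal.

The situation is quite different for functionals which depend on second derivatives. To our knowledge, Steiner's inequality for the total $j$-th mean curvature, $j\ge1$, has not been available beyond convex bodies, where it rests on the theory of mixed volumes (see \cite{Gh} for a recent use of its equality cases). For Hessian integrals, Tso \cite{Ts} and Trudinger \cite{Tr2} replaced the classical rearrangements by a radial one which preserves a quermassintegral of the level sets.

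Even the simplest consequence of such an inequality, the minimality of the ball among $j$-convex domains of given volume, has a long history. It was stated by Trudinger \cite{Tr}, but the reduction argument there is incomplete, as noted by Guan and Li \cite{GL}, who settled the star-shaped case. It was later obtained for $(j+1)$-convex domains by Chang and Wang \cite{CW} and Qiu \cite{Qi}, and it is known for $j=1$, see \cite{AFM}. Recent results cover spiral-star-shaped \cite{Li} and axisymmetric \cite{SW} domains.

In this paper we prove Steiner's inequality for all these curvature integrals, in every codimension, with no assumption on the shape or on the topology of the set. Since the symmetral of a smooth set usually has re-entrant edges, the inequality has to be formulated by means of supersets, as one does for a capacity. In this form it holds for all compact sets. We also show that, under a nondegeneracy condition which cannot be dropped, equality forces symmetry, and we prove the corresponding inequality for Hessian integrals.

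The methods of the first order theory do not apply here. Slicing and Jensen's inequality have no counterpart for curvatures, and a polarization creates edges which carry curvature. Our way around this is to leave the set alone and to rearrange instead the datum $f$ of a prescribed curvature equation $F[u]=fe^u$ for a graph over a ball. We attach an energy to $f$ and prove that Steiner rearrangement lowers it, using only that $F$ is elliptic, reflection invariant and has a self-adjoint linearization. Sets are then recovered as level sets of very tall graphs.

Several ingredients are borrowed. Enclosing a domain by means of an obstacle problem for a curvature equation is Trudinger's idea \cite{Tr}. The exponential penalization is modelled on Berman's approximation of plurisubharmonic envelopes \cite{Be}. Polarizing along a sweeping hyperplane is the mechanism of Solynin's continuous symmetrization \cite{So}, see also \cite{BS}, and we combine it with Alexandrov's reflection argument \cite{Al} and a compactness argument in the style of Baernstein and Taylor \cite{BT}. We do not prove here the Alexandrov--Fenchel inequalities between two curvature integrals, which Steiner symmetrization does not reach.

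Section \ref{sec:states} contains the statements and Section \ref{sec:back} the background. The energy is studied in Section \ref{sec:energy}. Section \ref{sec:curv} deals with curvature integrals and Section \ref{sec:hess} with Hessian integrals.

\section{Statement of the main results}\label{sec:states}

Fix $1\le k\le n$ and write $z=(x,y)\in\R^{n-k}\times\R^k$. For $E\subset\R^n$ set $E_x:=\{y:(x,y)\in E\}$. The \emph{Steiner symmetral in codimension $k$} of a compact set $K$, and of a bounded open set $U$, is
\[
K^\sigma:=\{(x,y):K_x\neq\emptyset,\ \omega_k|y|^k\le\Ha^k(K_x)\},\qquad
U^\sigma:=\{(x,y):\omega_k|y|^k<\Ha^k(U_x)\},
\]
where $\omega_k$ is the volume of the unit ball of $\R^k$. Then $K^\sigma$ is compact, $U^\sigma$ is open, and $K\subset U$ implies $K^\sigma\subset U^\sigma$. For $k=n$ we get Schwarz symmetrization. If $f$ is continuous, $f\ge c$, and $f=c$ outside a bounded set, its \emph{Steiner rearrangement} $f^\sigma\ge c$ is defined by $\{f^\sigma>t\}=\{f>t\}^\sigma$ for $t>c$. A set is \emph{Steiner symmetric} if it equals its symmetral. A function is Steiner symmetric if, for each $x$, it is a non-increasing function of $|y|$.

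Let $S_j$ be the $j$-th elementary symmetric function and let $\Gamma_j:=\{S_1>0,\dots,S_j>0\}$. We put $S_j^+:=S_j$ on $\Gamma_j$ and $S_j^+:=0$ elsewhere. This is a continuous function. Let $U$ be a smooth bounded open set, not necessarily connected, with outer normal $\nu$ and principal curvatures $\kappa$, positive for a ball. We define
\[
Q_j(U):=\int_{\partial U}S_j(\kappa)\,d\Ha^{n-1},\qquad
Q_j^+(U):=\int_{\partial U}S_j^+(\kappa)\,d\Ha^{n-1}.
\]
The set $U$ is \emph{$j$-convex} if $\kappa\in\overline\Gamma_j$ everywhere, and \emph{strictly} so if $\kappa\in\Gamma_j$. For such sets $Q_j^+=Q_j$. In general $Q^+_j(U)\le\int_{\partial U}\max\{S_j(\kappa),0\}$. The \emph{outer quermassintegral} of a compact set is
\[
Q_j^*(K):=\inf\{Q_j^+(U):U\supset K\text{ smooth, bounded and open}\}.
\]
By taking parallel sets we see that $Q^*_j(\overline\Omega)\le Q_j^+(\Omega)$ when $\Omega$ is smooth.

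From now on $1\le j\le n-2$. The case $j=0$ is the perimeter, and $Q_{n-1}$ is a topological invariant.

\begin{theorem}\label{thm:main}
Let $K\subset\R^n$ be compact and let $U\supset K$ be a smooth bounded open set. For every $\eps>0$ there is a smooth, bounded, strictly $j$-convex and Steiner symmetric open set $U'\supset K^\sigma$ such that
\[
Q_j(U')\le Q_j^+(U)+\eps .
\]
In particular, for every compact set $K$,
\begin{equation}\label{eq:main}
Q_j^*(K^\sigma)\le Q_j^*(K).
\end{equation}
\end{theorem}

The next result shows that $Q_j^*$ does extend the classical quantities. For a compact convex set, $Q_j$ denotes the usual continuous extension from smooth convex bodies. By \emph{star-shaped} we mean that $(z-z_0)\cdot\nu>0$ on the boundary for some $z_0$.

\begin{proposition}\label{prop:ext}
If $K$ is compact and convex, then $Q_j^*(K)=Q_j(K)$. If $\Omega$ is a smooth, bounded, star-shaped and strictly $(j+1)$-convex domain, then $Q_j^*(\overline\Omega)=Q_j(\Omega)$.
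\end{proposition}

The following is an immediate consequence of \eqref{eq:main} and Proposition \ref{prop:ext}.

\begin{corollary}
Let $\Omega$ be any smooth bounded open set. If $\Omega^\sigma$ is convex, or if it is smooth, star-shaped and strictly $(j+1)$-convex, then
\[
Q_j(\Omega^\sigma)\le Q_j^+(\Omega).
\]
In particular, taking $k=n$, every smooth bounded $j$-convex set satisfies
\[
\int_{\partial\Omega}S_j(\kappa)\,d\Ha^{n-1}\ge n\binom{n-1}{j}\,\omega_n^{\frac{j+1}{n}}\,|\Omega|^{\frac{n-1-j}{n}} .
\]
\end{corollary}

We turn to the equality cases. As in \cite{CCF,Ca}, one has to control the part of the boundary which is parallel to the $y$-directions. Denoting by $\nu_y$ the $y$-component of $\nu$, we require that
\begin{equation}\label{eq:N}
\text{wherever $\nu_y=0$, the second fundamental form is nondegenerate on $\{0\}\times\R^k$.}
\end{equation}
This condition is empty for $k=n$.

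\begin{theorem}\label{thm:equal}
Let $\Omega$ be a smooth, bounded, connected and strictly $(j+1)$-convex open set satisfying \eqref{eq:N}. If $Q_j^*\bigl((\overline\Omega)^\sigma\bigr)=Q_j(\Omega)$, then $\Omega$ is a translate of $\Omega^\sigma$ in the $y$-plane.
\end{theorem}

\begin{remark}
Condition \eqref{eq:N} cannot be removed. Let $k=1$ and $j\le n-3$. Take a smooth body of revolution $\{|x|<r(y)\}$ which has positive curvatures near its poles, with $r$ even, non-increasing in $|y|$, and equal to a constant in $(0,\max r)$ on two opposite intervals. It is star-shaped, and after a large stretching in $y$ it is strictly $(j+1)$-convex. Now lengthen one of the two cylindrical pieces and shorten the other by the same amount. The new domain is not symmetric, while $Q_j$ and the symmetral have not changed. By Proposition \ref{prop:ext} it is a case of equality.
\end{remark}

Our last result concerns functions. Let $B$ be a ball centered at the origin. If $u\le0$ vanishes on $\partial B$, we extend it by zero and put $u_\sigma:=-(-u)^\sigma$. For a symmetric matrix, $S_m$, $S_m^+$ and $\Gamma_m$ refer to its eigenvalues.

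\begin{theorem}\label{thm:hess}
Let $1\le m\le n$ and let $u\in C^\infty(\overline B)$ be non-positive and vanish on $\partial B$. For every $\eps>0$ there is $v\in C^\infty(\overline B)$, vanishing on $\partial B$, such that $D^2v\in\Gamma_m$, the function $-v$ is Steiner symmetric, $v\le u_\sigma+\eps$, and
\[
\int_B(-v)S_m(D^2v)\,dz\le\int_B(-u)S_m^+(D^2u)\,dz+\eps .
\]
\end{theorem}

When $D^2u\in\overline\Gamma_m$, the integral on the right is the $m$-Hessian integral of $u$, and for $m=1$ it is then the Dirichlet integral. In particular the Hessian capacity of a compact set $K\subset B$, that is, the infimum of these integrals over such $u$ with $u\le-1$ on $K$, does not increase under Steiner symmetrization.

\section{Background}\label{sec:back}

For a real $n\times n$ matrix $J$, let $S_i(J)$ be the sum of its principal $i\times i$ minors and let $T_i(J):=\sum_{l=0}^i(-1)^lS_{i-l}(J)J^l$ be the Newton tensor. For a unit vector $\nu$, let $J^\nu$ be the compression of $J$ to $\nu^\perp$. We use the following standard facts (see \cite{Re,CNS3,Wa}).

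The differential of $S_m$ at $J$ is $Z\mapsto\tr(T_{m-1}(J)Z)$, and $\nu\cdot T_i(J)\nu=S_i(J^\nu)$. For vector fields $X,Y$, with $(DX)_{ab}=\partial_bX_a$,
\begin{equation}\label{eq:div}
\tr\bigl(T_{m-1}(DX)DY\bigr)=\dive\bigl(T_{m-1}(DX)Y\bigr),\qquad
mS_m(DX)=\dive\bigl(T_{m-1}(DX)X\bigr).
\end{equation}
The symmetric matrices in $\Gamma_m$ form a convex cone. If $J$ is one of them, then $T_i(J)$ is positive definite for $i<m$, so that $J^\nu\in\Gamma_{m-1}$. Moreover $J+P\in\Gamma_m$ and $S_m(J+P)\ge S_m(J)$ whenever $P\ge0$.

We treat two operators at the same time. We write $F[u]:=S_m(DX_u)$, where
\[
\text{(C)}\quad X_u:=\frac{\nabla u}{\sqrt{1+|\nabla u|^2}},\quad 2\le m\le n-1;\qquad\qquad
\text{(H)}\quad X_u:=\nabla u,\quad 1\le m\le n.
\]
In both cases $DX_u=G\,D^2u$, where $G=G(\nabla u)$ is symmetric, positive definite and scalar on $\nabla u^\perp$. Thus $DX_u$ is similar to the symmetric matrix $J_u:=G^{1/2}D^2u\,G^{1/2}$. In case (C) its eigenvalues are the principal curvatures of the graph of $u$. We call $u$ \emph{admissible} at a point if $J_u\in\Gamma_m$ there. Monotonicity of $S_m$ gives the following principle.
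\begin{equation}\label{eq:touch}
\begin{gathered}
\text{If $u-v$ has a local maximum at $z$ and $u$ is admissible at $z$,}\\
\text{then $v$ is admissible at $z$ and $F[u](z)\le F[v](z)$.}
\end{gathered}
\end{equation}
By \eqref{eq:div}, the linearization of $F$ at an admissible function is
\begin{equation}\label{eq:lin}
\varphi\mapsto\dive(M\nabla\varphi),\qquad M:=G^{1/2}T_{m-1}(J_u)G^{1/2},
\end{equation}
and $M$ is symmetric and positive definite.

Where $\nabla u\ne0$, write $X_u=s\nu$ with $s=|X_u|$, and let $\kappa$ be the principal curvatures of the sublevel set of $u$ through the point. Then $(DX_u)^\nu=J_u^\nu$ has eigenvalues $s\kappa$. Hence regular sublevel sets of admissible functions are strictly $(m-1)$-convex. If $u$ is constant on the boundary of a smooth bounded set $D$ and $X_u=s\nu$ there, \eqref{eq:div} gives
\begin{equation}\label{eq:flux}
m\int_DF[u]\,dz=\int_{\partial D}s^mS_{m-1}(\kappa)\,d\Ha^{n-1}.
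\end{equation}

Finally, let $\eta>0$ and $Y:=X_u/\sqrt{\eta^2+s^2}$. With $\theta:=\eta^2/(\eta^2+s^2)$ we have
$DY=(\eta^2+s^2)^{-1/2}\bigl(I-(1-\theta)\nu\otimes\nu\bigr)DX_u$. Since $S_i$ is affine in each row,
\begin{equation}\label{eq:row}
S_i(DY)=(\eta^2+s^2)^{-i/2}\bigl[\theta S_i(DX_u)+(1-\theta)s^iS_i(\kappa)\bigr],
\end{equation}
where the last term is absent at critical points of $u$.

The only deep result needed for Theorems \ref{thm:main} and \ref{thm:hess} is the classical solvability of the Dirichlet problem in a ball.

\begin{theorem}\label{thm:exist}
Let $B$ be a ball and let $\psi\in C^\infty(\overline B\times\R)$ satisfy $\psi>0$ and $\psi_u\ge0$. Assume that some admissible $\underline u\in C^\infty(\overline B)$ vanishes on $\partial B$ and satisfies $F[\underline u]\ge\psi(z,\underline u)$. Then there is an admissible $u\in C^\infty(\overline B)$ with $F[u]=\psi(z,u)$ in $B$ and $u=0$ on $\partial B$.
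\end{theorem}

In case (C) this goes back to Caffarelli, Nirenberg and Spruck \cite{CNS5} and Ivochkina \cite{Iv}. For right-hand sides depending on $u$ see \cite{JW}, where $\psi$ may even vanish; for $\psi>0$, smoothness follows from the Evans--Krylov and Schauder theories. For case (H) see \cite{CNS3,Gu,Wa}.

We also recall polarization. Given a unit vector $e\in\{0\}\times\R^k$ and $t\le0$, let $H=H_{e,t}:=\{z\cdot e>t\}$ and let $\rho$ be the reflection in $\partial H$. Then
\begin{equation}\label{eq:rho}
|\rho z|^2-|z|^2=2|t|\,|\rho z-z|\qquad\text{for }z\in H .
\end{equation}
The polarization $g^H$ of $g$ equals $\max\{g,g\circ\rho\}$ in $H$ and $\min\{g,g\circ\rho\}$ outside $H$. Equivalently,
\begin{equation}\label{eq:pol}
g^H=g+p-p\circ\rho,\qquad p:=(g\circ\rho-g)_+\,\chi_H .
\end{equation}
It does not increase the Lipschitz constant and it preserves the distribution of each $g(x,\cdot)$, see \cite{BS}. A continuous function $g$ is Steiner symmetric if and only if $g\circ\rho\le g$ in $H_{e,t}$ for all such $e$ and all $t<0$. Indeed, if $|y|<|y'|$, the hyperplane bisecting $(x,y)$ and $(x,y')$ is of this type.

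\section{Rearrangement of the datum}\label{sec:energy}

Let $B=B(0,R)$. Denote by $\cP$ the set of positive continuous functions $f$ on $\overline B$, subject in case (C) to the condition $f<(2R)^{-m}$ on $\partial B$. This set is open and convex, and it contains $\tau f$ for $0<\tau\le1$ whenever it contains $f$. For smooth $f\in\cP$ we consider the problem
\begin{equation}\label{eq:pde}
F[u]=fe^u\ \text{ in }B,\qquad u=0\ \text{ on }\partial B .
\end{equation}
For large $\Lambda$ the function $\underline u=\Lambda(|z|^2-R^2)$ is a subsolution. This is clear in case (H). In case (C), the graph of $\underline u$ is convex and $n-1\ge m$ of its curvatures exceed $1/(2R)$, so that $F[\underline u]\ge(2R)^{-m}$. On the other hand $fe^{\underline u}<(2R)^{-m}$, near $\partial B$ by assumption and elsewhere because $\Lambda$ is large.

Hence \eqref{eq:pde} has an admissible solution $u_f$. It has no interior local maximum, so $u_f\le0$. Applying \eqref{eq:touch} at a positive maximum of $u_f-u_g$ we get
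\begin{equation}\label{eq:comp}
u_f-u_g\le\max_{\overline B}\,(\log g-\log f)_+ .
\end{equation}
Therefore $u_f$ is unique, and $f\mapsto u_f$ extends to a continuous map from $\cP$ to $C(\overline B)$ which still satisfies \eqref{eq:comp}. We define the \emph{mass} and the \emph{energy} of $f\in\cP$ as
\[
\mu(f):=\int_Bfe^{u_f}\,dz,\qquad
\E(f):=\int_0^1\mu(\tau f)\,\frac{d\tau}{\tau}=\int_0^1\!\!\int_Bfe^{u_{\tau f}}\,dz\,d\tau .
\]
By \eqref{eq:comp} both are continuous on $\cP$. For this reason it is enough to prove the next two lemmas for smooth data.

\begin{lemma}\label{lem:energy}
Let $f,g\in\cP$. If $f\le g$, then $\mu(f)\le\mu(g)$. Moreover, with $f_\tau:=f+\tau(g-f)$,
\begin{equation}\label{eq:dE}
\E(g)-\E(f)=\int_0^1\!\!\int_B(g-f)\,e^{u_{f_\tau}}\,dz\,d\tau .
\end{equation}
\end{lemma}

\begin{proof}
If $f\le g$, then $u_g\le u_f\le0$, so $|X_{u_g}|\ge|X_{u_f}|$ on $\partial B$. The first claim follows from \eqref{eq:flux} with $D=B$.

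By the implicit function theorem, $u=u_f$ depends smoothly on $f$. By \eqref{eq:lin}, its derivative $\varphi_h$ in a direction $h$ vanishes on $\partial B$ and solves
\[
\dive(M\nabla\varphi_h)-fe^u\varphi_h=he^u .
\]
Hence
\[
\int_Bh'e^u\varphi_h\,dz=-\int_B\bigl(M\nabla\varphi_h\cdot\nabla\varphi_{h'}+fe^u\varphi_h\varphi_{h'}\bigr)\,dz
\]
is symmetric in $h$ and $h'$. This means that the $1$-form $h\mapsto\int_Bhe^{u_f}dz$ is closed. It is also bounded, because $u_f\le0$. Integrating it around the triangle with vertices $0$, $f$, $g$, after cutting off a small corner at $0$, we obtain \eqref{eq:dE}.
\end{proof}

For $H=H_{e,t}$ with $t\le0$ we set $B_H:=\{z\in H:\rho z\in B\}$. By \eqref{eq:rho}, $B_H\subset B$.

\begin{lemma}\label{lem:refl}
For every $f\in\cP$,
\[
u_f-u_f\circ\rho\le\sup_{B_H}\,(\log f\circ\rho-\log f)_+\qquad\text{in }B_H .
\]
In particular, if $f$ is Steiner symmetric, so is $-u_f$.
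\end{lemma}

\begin{proof}
At a point $z\in\partial B_H$, either $\rho z=z$ or $u_f(\rho z)=0\ge u_f(z)$. So a positive maximum of $u_f-u_f\circ\rho$ is attained at an interior point. Since $F$ commutes with reflections, \eqref{eq:touch} gives $fe^{u_f}\le(f\circ\rho)\,e^{u_f\circ\rho}$ at that point.
\end{proof}

The following theorem is the heart of the paper.

\begin{theorem}\label{thm:E}
Let $f$ be a Lipschitz function on $\R^n$ such that $f\ge c>0$, $f=c$ outside $B$, and $f\in\cP$. Then $\E(f^\sigma)\le\E(f)$.
\end{theorem}

\begin{proof}
Let $\ell$ be the Lipschitz constant of $f$. Let $\cK$ be the set of all $\ell$-Lipschitz functions $g\ge c$ which equal $c$ outside $B$ and are such that $g(x,\cdot)$ and $f(x,\cdot)$ are equidistributed for every $x$. The set $\cK$ is compact for uniform convergence. It is stable under polarization by $H_{e,t}$ with $t\le0$, because of \eqref{eq:rho}.

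\step1 Let $g\in\cK$ be such that $g^{H_{e,t}}=g$, and let $H:=H_{e,t+h}$ with $t<t+h\le0$. We claim that
\begin{equation}\label{eq:step}
\E(g^H)\le\E(g)+\frac{4\ell^2|B|}{c}\,h^2 .
\end{equation}
The reflections in the two hyperplanes differ by a translation of length $2h$. Hence, with $\rho$ the reflection in $\partial H$, we have $g\circ\rho-g\le2\ell h$ in $H$. The function $p$ in \eqref{eq:pol} therefore satisfies $0\le p\le2\ell h$, and it vanishes outside $B_H$.

The functions $g_\tau:=g+\tau(p-p\circ\rho)$, $0\le\tau\le1$, satisfy $g_\tau\ge c$ and
\[
g_\tau\circ\rho-g_\tau=g\circ\rho-g-2\tau p\le2\ell h\qquad\text{in }H .
\]
By Lemma \ref{lem:refl}, $u_{g_\tau}-u_{g_\tau}\circ\rho\le2\ell h/c$ in $B_H$. Since $u_{g_\tau}\le0$, formula \eqref{eq:dE} yields
\[
\E(g^H)-\E(g)=\int_0^1\!\!\int_{B_H}p\,\bigl(e^{u_{g_\tau}}-e^{u_{g_\tau}\circ\rho}\bigr)\,dz\,d\tau\le|B|\cdot2\ell h\cdot\frac{2\ell h}{c},
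\]
which is \eqref{eq:step}.

\step2 Let $g$ minimize $m_2(g):=\int(g-c)|z|^2dz$ on the non-empty compact set $\cK\cap\{\E\le\E(f)\}$. Fix $e$ and $t\in(-R,0)$. Given $N\in\mathbb N$, set $h:=(t+R)/N$ and $t_i:=-R+ih$, and define
\[
g_0:=g,\qquad g_i:=(g_{i-1})^{H_{e,t_i}}\quad(i=1,\dots,N).
\]
Polarization by $H_{e,-R}$ leaves $g_0$ unchanged, and polarization by $H_{e,t_i}$ leaves $g_i$ unchanged. So \eqref{eq:step} applies at each stage, and $\E(g_N)\le\E(g)+C/N$.

Let $p_i$ and $\rho_i$ be the function in \eqref{eq:pol} and the reflection at the $i$-th stage. By \eqref{eq:rho},
\[
m_2(g_{i-1})-m_2(g_i)=2|t_i|\int p_i(z)\,|\rho_iz-z|\,dz .
\]
Since $|t_i|\ge|t|$, for every $1$-Lipschitz function $\varphi$ we get
\begin{equation}\label{eq:move}
\Bigl|\int(g_N-g)\varphi\,dz\Bigr|\le\sum_{i=1}^N\int p_i(z)\,|\rho_iz-z|\,dz\le\frac{m_2(g)-m_2(g_N)}{2|t|}.
\end{equation}
As $N\to\infty$, a subsequence of the final functions $g_N$ converges to some $g'\in\cK$. This limit satisfies $\E(g')\le\E(f)$ and is unchanged by polarization by $H_{e,t}$. By minimality $m_2(g')\ge m_2(g)$, and then \eqref{eq:move} forces $g'=g$.

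Thus $g$ is unchanged by all the polarizations with $t<0$, those with $t\le-R$ being trivial. So $g$ is Steiner symmetric, and since $g\in\cK$ we conclude that $g=f^\sigma$.
\end{proof}

\begin{remark}\label{rk:moll}
Convolution with radially decreasing mollifiers preserves Steiner symmetry. Hence $f^\sigma$ is a uniform limit of smooth Steiner symmetric elements of $\cP$.
\end{remark}

\section{Curvature integrals}\label{sec:curv}

In this section we are in case (C), with $m=j+1$. We first encode a set in a datum of small mass.

\begin{lemma}\label{lem:datum}
Let $K\subset U$ be as in Theorem \ref{thm:main}, let $B\supset\overline U$, let $\eps>0$ and set $A:=(Q_j^+(U)+\eps)/m$. There are an open set $U_0$ with $K\subset U_0\subset U$ and a constant $c>0$ with the following property. For every $L>1$ there is a smooth $f\in\cP$, with $f\ge c$ and $f=c$ outside $B$, such that
\[
f\ge ce^L\ \text{ in }U_0,\qquad\mu(f)\le A,\qquad\E(f)\le A(L+1).
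\]
\end{lemma}

\begin{proof}
Let $d$ be the signed distance from $\partial U$, negative in $U$. Let $\delta>0$ be so small that $d$ is smooth on $\{|d|\le\delta\}$ and $K\subset U_0:=\{d<-\delta\}$. Choose a smooth non-decreasing function $\phi$, equal to $-L$ on $(-\infty,-\delta]$ and to $0$ on $[0,\infty)$, such that $\phi'$ is first non-decreasing and then non-increasing. Put $g:=\phi(d)$ and $s:=\phi'/\sqrt{1+\phi'^2}$.

In the collar $\{-\delta\le d\le0\}$ the eigenvalues of $DX_g$ are $s'(d)$ and $s(d)\kappa$, where $\kappa$ are the curvatures of the level set of $d$. Therefore
\[
F[g]=s's^jS_j(\kappa)+s^mS_m(\kappa).
\]
Where $g$ is admissible we have $\kappa\in\Gamma_j$. Hence the continuous function $F^+:=S_m^+(J_g)$, which vanishes outside the collar, satisfies
\[
F^+\le\tfrac1m\bigl((s^m)'\bigr)_+S_j^+(\kappa)+C,
\]
with $C$ depending only on $U$. The positive variation of $s^m$ is at most $1$. So, by the coarea formula,
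\[
\int_BF^+dz\le\frac1m\sup_{-\delta\le r\le0}Q_j^+(\{d<r\})+C'\delta .
\]
We fix $\delta$, independently of $L$, so that the right-hand side is less than $A-\eps/(2m)$. We also fix $c<(2R)^{-m}$ with $0<c|B|<\eps/(4m)$. Then there is a smooth function $a\ge F^++c$, equal to $c$ outside a compact subset of $B$, with $\int_Ba\,dz\le A$. We set $f:=ae^{-g}$.

We claim that $u_f\le g$. Both functions vanish on $\partial B$. At a positive maximum of $u_f-g$, \eqref{eq:touch} would give $a<ae^{u_f-g}=F[u_f]\le F^+$, which is absurd. It follows that $\mu(f)\le\int_Ba\,dz\le A$.

By Lemma \ref{lem:energy}, $\mu(\tau f)\le A$ for all $\tau\le1$. We also have $\mu(\tau f)\le\tau\int_Bf\,dz\le\tau e^LA$. Using the second bound for $\tau<e^{-L}$ and the first one for $\tau>e^{-L}$, we get $\E(f)\le A+AL$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume $K\neq\emptyset$. Take $B$, $A$, $U_0$, $c$ and $f$ as in Lemma \ref{lem:datum}, with $L$ large. The constants $r$, $C_1$, $C_2$ below do not depend on $L$.

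\step1 We symmetrize the datum. By Theorem \ref{thm:E} and Remark \ref{rk:moll}, there is a smooth Steiner symmetric $\tilde f\in\cP$ such that
\[
\E(\tilde f)\le A(L+2),\qquad\tilde f\ge\tfrac12ce^L\ \text{ in }U_0^\sigma .
\]
Let $\tau_0:=e^{\sqrt L-L}$ and $u:=u_{\tau_0\tilde f}$. By Lemma \ref{lem:refl}, $-u$ is Steiner symmetric. Since $\mu(\tau\tilde f)$ is non-decreasing in $\tau$, the definition of $\E$ gives $(L-\sqrt L)\,\mu(\tau_0\tilde f)\le\E(\tilde f)$. That is,
\begin{equation}\label{eq:mass}
\int_BF[u]\,dz\le A\,\frac{L+2}{L-\sqrt L}.
\end{equation}

\step2 We show that $u$ is very negative on $K^\sigma$. Choose $r>0$ such that $\overline B(z_0,r)\subset U_0^\sigma$ for every $z_0\in K^\sigma$. For such a point let $b(z):=-\sqrt{r^2-|z-z_0|^2}$. The graph of $b$ is vertical at the boundary of $B(z_0,r)$, so $u-b$ attains its maximum over the closed ball at an interior point $z_1$. By \eqref{eq:touch},
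\[
\tfrac12ce^{\sqrt L}e^{u(z_1)}\le F[u](z_1)\le F[b](z_1)=\tbinom nm r^{-m}.
\]
Moreover $u(z_0)\le u(z_1)+b(z_0)-b(z_1)\le u(z_1)$. Hence
\begin{equation}\label{eq:deep}
u\le C_1-\sqrt L\qquad\text{on }K^\sigma .
\end{equation}

\step3 We select a level at which the graph of $u$ is almost vertical. Let $s=|X_u|$, and let $\kappa$ be the curvatures of the sublevel sets of $u$. Apply \eqref{eq:row} with $i=j$. Since $u$ is admissible, $S_j(DY)\ge0$ everywhere. Also $S_j(DY)\to S_j(\kappa)$ on $\{\nabla u\ne0\}$ as $\eta\to0$.

On $\partial B$ the field $Y$ is a multiple $|Y|\le1$ of the outer normal. So, exactly as in \eqref{eq:flux},
\[
j\int_BS_j(DY)\,dz\le\int_{\partial B}S_{j-1}(\kappa)\,d\Ha^{n-1}.
\]
By Fatou's lemma, $\int_{\{\nabla u\neq0\}}S_j(\kappa)\,dz\le C_2$. Now $|\nabla u|(1-s^m)\le m|\nabla u|(1-s)\le m$, and the coarea formula gives
\[
\int_{-\infty}^0dt\int_{\{u=t\}}(1-s^m)S_j(\kappa)\,d\Ha^{n-1}\le mC_2 .
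\]
By Sard's theorem there is a regular value $t\in(C_1-\sqrt L,0)$ for which the inner integral is at most $2mC_2/(\sqrt L-C_1)$.

The set $U':=\{u<t\}$ is compactly contained in $B$. It is smooth, strictly $j$-convex and Steiner symmetric, and it contains $K^\sigma$ by \eqref{eq:deep}. Finally, by \eqref{eq:flux} and \eqref{eq:mass},
\[
Q_j(U')=m\int_{U'}F[u]\,dz+\int_{\partial U'}(1-s^m)S_j(\kappa)\,d\Ha^{n-1}
\le\bigl(Q_j^+(U)+\eps\bigr)\frac{L+2}{L-\sqrt L}+\frac{2mC_2}{\sqrt L-C_1}.
\]
For large $L$ this is less than $Q_j^+(U)+2\eps$. Since $\eps$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
\step1 Let $U$ be a smooth open set with $\overline U\subset B$. Let $q\in C^\infty(\overline B)$ be such that $D^2q\in\Gamma_m$ everywhere, and such that the curvatures of its sublevel sets lie in $\overline\Gamma_m$ wherever $\nabla q\neq0$. Assume that $0$ is a regular value of $q$ and that $Z:=\{q\le0\}\subset U$. We claim that $Q_j(Z)\le Q_j^+(U)$.

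For $\Lambda>0$ let $b:=\Lambda(q-\max q)\le0$. Then $X_b=\nabla q/\sqrt{\Lambda^{-2}+|\nabla q|^2}$. Formula \eqref{eq:row}, applied to the field $\nabla q$ for $i=1,\dots,m$, shows that $b$ is admissible.

Apply Lemma \ref{lem:datum} with $K=Z$, and take $L$ so large that $F[b]e^{-b}\le ce^L$. Choose a smooth $\chi$ with $0<\chi\le1$, equal to $1$ on $Z$, and so small outside $U_0$ that $f':=\chi F[b]e^{-b}\le f$. Then $f'\in\cP$ and $F[b]\ge f'e^b$, so \eqref{eq:touch} gives $b\le u_{f'}$. Therefore
\[
\int_{\partial Z}|X_b|^mS_j(\kappa)\,d\Ha^{n-1}=m\int_ZF[b]\,dz\le m\,\mu(f')\le m\,\mu(f)\le Q_j^+(U)+\eps .
\]
The claim follows on letting $\Lambda\to\infty$ and $\eps\to0$.

\step2 Let $K$ be convex. Mollify the distance from $K$, add a small multiple of $|z|^2$ and subtract a suitable small constant. This produces smooth uniformly convex functions $q$ for which $Z$ contains $K$ in its interior and is arbitrarily close to $K$. Step 1, together with the monotonicity and the continuity of $Q_j$ on convex sets, gives $Q_j^*(K)=Q_j(K)$.

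\step3 Let $\Omega$ be strictly $m$-convex and star-shaped about the origin. By the theorem of Gerhardt \cite{Ge} and Urbas \cite{Ur}, the outward flow with speed $S_m^{-1/m}$ preserves both properties and converges smoothly, after rescaling, to a sphere centered at the origin. So there is a smooth family $p_\tau$, $0\le\tau\le1$, of gauge functions of such domains, where $p_0(z)=|z|$ and $p_1$ is the gauge of $\Omega$.

Let $\tau:\R\to[0,1]$ be smooth, equal to $0$ near $-\infty$ and to $1$ on $[0,\infty)$. If $|\tau'|$ is small enough, the hypersurfaces $\{p_{\tau(t)}=e^t\}$, $t\in\R$, foliate $\R^n\setminus\{0\}$. Define $w:=e^{2t}$ on the leaf of index $t$. Then $w=|z|^2$ near the origin, $\nabla w\ne0$ elsewhere, and $\{w<1\}=\Omega$. Away from the origin,
\[
S_i(D^2w+N\nabla w\otimes\nabla w)=S_i(D^2w)+N|\nabla w|^{i+1}S_{i-1}(\kappa).
\]
Hence, for large $N$, the function $q:=e^{Nw}-e^N$ satisfies the assumptions of Step 1, with $Z=\overline\Omega$. This gives $Q_j^*(\overline\Omega)\ge Q_j(\Omega)$, and the opposite inequality was noted in Section \ref{sec:states}.
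\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equal}]
Note that $\partial\Omega$ is connected, because the boundary of a cavity would contain a point with negative curvatures. Let $\pi(x,y):=x$ and $D:=\pi(\Omega)$. Call a point of $\partial\Omega$ \emph{regular} if $\nu_y\ne0$ there. By \eqref{eq:N}, regular points are dense, and each fibre of $\pi$ contains only finitely many other boundary points.

\step1 We claim that $S_m(\kappa)$ takes the same value at any two regular points $z$, $z'$ of one fibre. Near $z$, write $\Omega$ as a subgraph $\{y\cdot e<h(x,y')\}$ in a suitable $y$-direction $e$, where $y'$ denotes the remaining $k-1$ coordinates. Replace $h$ by $h+\tau\zeta(x)\chi(y')$, where $\zeta$ and $\chi$ are non-negative bump functions and $\int\chi=1$ (if $k=1$, take $\chi=1$). Do the same near $z'$, with the same $\zeta$ and with $-\tau$ in place of $\tau$.

For small $|\tau|$ we obtain strictly $m$-convex sets $\Omega_\tau$ whose closures all have the same symmetral. By \eqref{eq:main},
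\[
Q_j(\Omega_\tau)\ge Q_j^*\bigl((\overline\Omega)^\sigma\bigr)=Q_j(\Omega),
\]
so the derivative of $Q_j(\Omega_\tau)$ at $\tau=0$ vanishes. This derivative is the integral of $mS_m(\kappa)$ against the normal velocity \cite{Re2}. Concentrating the bump functions, we obtain the claim.

\step2 For $x\in D$ the boundary of $\Omega_x$ contains a regular point. If $k\ge2$ this holds because that boundary is infinite. If $k=1$, the largest endpoint of $\Omega_x$ is regular by \eqref{eq:N}. At regular points $\pi|_{\partial\Omega}$ is a submersion. By Step 1 there is thus a smooth function $\lambda$ on $D$ such that $S_m(\kappa)=\lambda\circ\pi$ at all regular points, and by density at all boundary points over $D$.

Now let $z\in\partial\Omega$ with $\pi(z)\notin D$. Choose coordinates $x=(x_1,x')$ with $\nu(z)=e_1$, so that $\Omega=\{x_1<h(x',y)\}$ near $z$. The function $h(x',\cdot)$ has a nondegenerate critical point there, which must be a maximum since the section of $\Omega$ is empty. By the Morse lemma with parameters, $h=h_0(x')-|w|^2$ in suitable coordinates $(x',w)$.

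In these coordinates $S_m(\kappa)$ is a smooth function which, by Step 1, depends on $w$ only through $|w|$. Its radial derivative is therefore $O(|w|)$. Hence $\lambda(\cdot,x')$ is Lipschitz on an interval $[a,h_0(x'))$, where $a<x_1(z)$ and the Lipschitz constant can be chosen independently of $x'$ close to $x'(z)$.

\step3 Let $\rho$ be the reflection in a hyperplane orthogonal to a $y$-direction $e$. Suppose that $\partial\Omega$ and $\rho(\partial\Omega)$ pass through a point $z$ with the same outer normal. Write them near $z$ as graphs of functions $h$ and $\tilde h$ over their common tangent plane, with curvatures $\kappa$ and $\tilde\kappa$. Since $\pi\circ\rho=\pi$, Step 2 gives
\[
|S_m(\kappa)-S_m(\tilde\kappa)|\le C|h-\tilde h|\qquad\text{near }z .
\]
This is clear if $\pi(z)\in D$. Otherwise we apply the second part of Step 2 at $z$ and at $\rho z$. The two intervals can be given the same left endpoint, so $\lambda(\cdot,x')$ is Lipschitz on their union. The inequality then holds where both points are regular, and everywhere by continuity.

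Since $\Gamma_m$ is an open convex cone, $h-\tilde h$ solves near $z$ a linear uniformly elliptic equation with bounded coefficients. So the strong maximum principle and Hopf's boundary lemma apply at every such contact point. Alexandrov's moving plane argument \cite{Al} now shows that $\Omega$ is symmetric about a hyperplane orthogonal to $e$, and that it meets each line parallel to $e$ in an interval.

All these hyperplanes contain the barycentre of $\Omega$. After translating the barycentre to $\{y=0\}$, each non-empty section $\Omega_x$ is convex and invariant under all reflections of $\R^k$. It is therefore a ball centered at the origin.
\end{proof}

\section{Hessian integrals}\label{sec:hess}

Here we are in case (H). Put $I(w):=\int_B(-w)S_m(D^2w)\,dz$. For smooth $f\in\cP$ we have
\begin{equation}\label{eq:EI}
\E(f)=\frac{I(u_f)}{m+1}+\mu(f).
\end{equation}
Indeed, by \eqref{eq:div}, the first variation of $I$ among functions vanishing on $\partial B$ is $\varphi\mapsto-(m+1)\int_BF[w]\varphi\,dz$. So along the path $\tau\mapsto\tau f$ both sides of \eqref{eq:EI} have derivative $\int_Bfe^{u_{\tau f}}dz$. Both tend to $0$ as $\tau\to0$, because $u_f\le u_{\tau f}\le0$.

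\begin{proof}[Proof of Theorem \ref{thm:hess}]
\step1 Choose a smooth function $a>S_m^+(D^2u)$ on $\overline B$ such that
\[
\int_B(-u)a\,dz\le\int_B(-u)S_m^+(D^2u)\,dz+\frac\eps2 .
\]
For large $\Lambda$ we have $f:=e^{-\Lambda u}\le f_1:=\Lambda^mae^{-\Lambda u}$. As in Lemma \ref{lem:datum}, \eqref{eq:touch} shows that $w:=u_{f_1}$ satisfies $d:=\Lambda u-w\ge0$. Hence $F[w]=\Lambda^mae^{-d}\le\Lambda^ma$ and
\[
(-w)F[w]=\Lambda^ma\,(-\Lambda u+d)\,e^{-d}\le\Lambda^ma\,(-\Lambda u+1).
\]
By \eqref{eq:dE}, $\E$ is non-decreasing. Using \eqref{eq:EI} we get
\[
\E(f)\le\E(f_1)\le\frac{\Lambda^{m+1}}{m+1}\int_B(-u)a\,dz+2\Lambda^m\int_Ba\,dz .
\]

\step2 Theorem \ref{thm:E} applies to $f$, with $c=1$, and $f^\sigma=e^{-\Lambda u_\sigma}$. By Remark \ref{rk:moll} there is a smooth Steiner symmetric $\tilde f\ge f^\sigma/2$ with $\E(\tilde f)\le\E(f)+1$. The function $v:=u_{\tilde f}/\Lambda$ is admissible, and $-v$ is Steiner symmetric by Lemma \ref{lem:refl}. By \eqref{eq:EI},
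\[
I(v)\le\frac{m+1}{\Lambda^{m+1}}\,\E(\tilde f)\le\int_B(-u)a\,dz+O(1/\Lambda).
\]
For large $\Lambda$ this is the required integral inequality.

Finally, fix a smooth function $b$ with $u_\sigma+\eps/2\le b\le u_\sigma+\eps$. A positive maximum of $v-b$ would be attained in the interior of $B$, and there \eqref{eq:touch} would give
\[
\tfrac12e^{\Lambda\eps/2}\le\tilde fe^{\Lambda v}=\Lambda^mS_m(D^2v)\le\Lambda^m\max_{\overline B}|S_m(D^2b)| .
\]
This is false for large $\Lambda$. Hence $v\le b\le u_\sigma+\eps$.
\end{proof}

\end{document}
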